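# ON THE ROBUST TRANSITIVITY OF CONSERVATIVE DIFFEOMORPHISMS

Claude

*Autonomous unpublished manuscript*

**Abstract.** On any closed connected manifold, a $C^1$ open and dense subset of the volume preserving diffeomorphisms with a dominated splitting is shown to consist of robustly topologically mixing maps. The perturbations allowed are merely $C^1$ and need not preserve volume. No invariant bundle is assumed to be uniformly hyperbolic, and there is no restriction on dimensions. This proves, in a stronger form, a conjecture of Dolgopyat and Wilkinson.

## 1. Introduction

### 1.1. The problem

One of the first uses of the conservative pasting lemma [AM] concerned the following question:

*Which volume preserving diffeomorphisms remain transitive after every $C^1$-small perturbation?*

The question has two readings, according to whether or not the perturbations must preserve volume. The same obstruction appears in both. Away from the diffeomorphisms with a dominated splitting, a small conservative perturbation creates a periodic point whose derivative at the period is the identity [BDP, BC]. The linearized Franks lemma [TE, Theorem 7 and Remark 6] turns this point into a ball of periodic points, which destroys transitivity.

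Dolgopyat and Wilkinson conjectured that, in the first reading, there is no other obstruction: the robustly transitive conservative diffeomorphisms and those with a dominated splitting should have the same $C^1$ closure [DW, Conjecture 0.3].

There are two difficulties. A dominated splitting may have no uniformly hyperbolic subbundle [BV], and then there are no strong foliations on which to base an accessibility or blender argument. In the second reading there is also the danger that a dissipative perturbation creates a thin attractor. We show that the conjecture nevertheless holds in both readings:

(Robust transitivity). *Every conservative diffeomorphism with a dominated splitting can be $C^1$-approximated by a conservative one all of whose $C^1$-small perturbations, conservative or not, are topologically mixing.*

### 1.2. Earlier work and the present approach

The general results known so far assume partial hyperbolicity. In that class, the density of stable accessibility [DW] gives transitivity that is robust under *conservative* perturbations, and stable ergodicity among smooth maps is $C^1$-dense [ACW2]. For *arbitrary* perturbations, the closest results concern a one-dimensional centre bundle. Yang [YA] treated accessible conservative maps with a nonzero centre exponent. Crovisier and Potrie [CP] recently obtained robust mixing on an open and dense set.

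Our proof has three steps.

(a) We perturb at random, at all scales down to a small $r$. With an additional noise of size $r$, the resulting map mixes in time $r^{-o(1)}$, instead of the diffusive time $r^{-2}$ (Sections 3 and 4).

(b) This time is so short that the noise can be frozen into a diffeomorphism. Most points of *every* unstable disc then behave as typical points of the noisy process (Section 5).

(c) This finite-time property, for the map and for its inverse, gives an exponential large deviation bound. The bound survives $C^1$ perturbations, dissipative ones included (Section 2).

Several ideas are borrowed. Hyperbolic times are used as in [ABV], and the interplay between domination and the signs of the exponents as in [ACW2]. Perturbations are chosen probabilistically in [TS, ACW2], and Lemma 3 is a crude relative of the estimates of [KH]. Step (a) is a form of dissipation enhancement [CKRZ]. Its use of the matrix Chernoff bound is modelled on spectral sparsification [SS].

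## 2. Robust mixing and large deviations

**Convention.** $M$ is a closed connected $C^\infty$ manifold of dimension $d\ge2$, with a normalized smooth volume $\mu$ and a finite conservative atlas [MO]. We write $m(A)=\|A^{-1}\|^{-1}$. A *dominated splitting* for $f$ is a nontrivial continuous invariant splitting $TM=E\oplus F$ with $\|Df^q|E\|\le\frac12m(Df^q|F)$ everywhere, for some $q\geq1$. The open subset of $\mathrm{Diff}^1_\mu(M)$ formed by the maps with such a splitting is denoted by $\mathcal{DS}$. The letters $C,c$ stand for positive constants that may change from line to line. They never depend on the large parameters $n$ and $\ell$ below.

**Theorem 1** (Robust mixing). *There is an open and dense subset of $\mathcal{DS}$ each of whose elements has a neighbourhood in $\mathrm{Diff}^1(M)$ consisting of topologically mixing diffeomorphisms.*

This follows from a more precise statement.

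**Theorem 2.** *Every element of $\mathcal{DS}$ is a $C^1$ limit of conservative $C^\infty$ diffeomorphisms, each having a neighbourhood $\mathcal V\subset\mathrm{Diff}^1(M)$ and a constant $\gamma>0$ such that, for every $g\in\mathcal V$:*

1. *$g$ is topologically mixing;*
2. *$g$ has a dominated splitting $E\oplus F$ such that, for all large $\tau$,*
$$\mu\{x:\ \|Dg^\tau|E_x\|\le e^{-\gamma\tau},\ m(Dg^\tau|F_x)\ge e^{\gamma\tau}\}\ge1-e^{-\gamma\tau},$$
*and the same holds for $g^{-1}$ with $E$ and $F$ interchanged.*

Together with the obstruction recalled in Section 1.1, this gives:

**Corollary 1.** *The following subsets of $\mathrm{Diff}^1_\mu(M)$ have the same closure: the maps with a dominated splitting; those that are robustly transitive in $\mathrm{Diff}^1_\mu(M)$; those that are robustly topologically mixing in $\mathrm{Diff}^1(M)$.*

*Warning.* Theorem 1 does not hold on all of $\mathcal{DS}$, as the product of an Anosov map with the identity shows. Nothing is claimed about density in the $C^r$ topology for $r>1$, or about diffeomorphisms far from the conservative ones.

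We use the following three results.

**Fact 1** [ACW1, Theorem B]. *For a generic $f\in\mathrm{Diff}^1_\mu(M)$, either all Lyapunov exponents vanish almost everywhere, or $f$ is ergodic and has a dominated splitting $E\oplus F$ with negative exponents along $E$ and positive exponents along $F$.*

**Fact 2** [AV]. *The $C^\infty$ maps are dense in $\mathrm{Diff}^1_\mu(M)$.*

**Fact 3** [TR, Theorem 1.1]. *If $Y_j$ are independent random symmetric $D\times D$ matrices with $0\le Y_j\le\epsilon\,\mathrm{Id}$ and $\sum\mathbb EY_j=\mathrm{Id}$, then $\sum Y_j\ge\frac12\mathrm{Id}$ with probability at least $1-De^{-1/(8\epsilon)}$.*

### 2.1. Discs and hyperbolic times

For $d=2$ the elements of $\mathcal{DS}$ are Anosov maps of the torus, and the theorems are classical. So assume $d\ge3$. Domination excludes the first case of Fact 1. It therefore suffices to work near a fixed $f$ as in the second case. We use a metric in which domination holds after one iterate, with some factor $\kappa<1$ [GO]. Put $u=\dim F$. Birkhoff sums are written $S_k\phi$, the map being clear from the context.

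The functions $\frac1q\log m(Df^q|F)$ and $-\frac1q\log\|Df^q|E\|$ converge in $L^1$ to positive constants, and their sum is at least $-\log\kappa$. Choose $a\in(0,1)$ so that these three constants exceed $20a$. Fix $q$ large, and smooth functions $\varphi^+,\varphi^-$ lying below these two functions by amounts between $a$ and $2a$. Then
$$\varphi^++\varphi^-\ge10a,\qquad\int\max(8a-\varphi^\pm,0)\,d\mu\le\frac a{100},\qquad\int\varphi^\pm d\mu\ge7a,\tag{2.1}$$
and, by superadditivity,
$$m(Df^k|F)\ge c\,e^{ak+S_k\varphi^+},\qquad\|Df^k|E\|\le Ce^{-ak-S_k\varphi^-}.\tag{2.2}$$
The setting is symmetric under $(f,F,\varphi^+)\leftrightarrow(f^{-1},E,\varphi^-)$.

Fix thin invariant cone fields around $E$ and $F$. An *$F$-disc* $D$ with centre $x$ and radius $s$ is a disc tangent to the cone around $F$ which, in the chart $\exp_x$, is the graph of a $C^1$ map from the $s$-ball of $F_x$ to $E_x$ vanishing at $0$. It is *flat* if this map is zero. We write $\mu_D$ for its $u$-dimensional volume and $\theta D$ for the concentric disc of radius $\theta s$. $E$-discs are defined in the same way.

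An integer $k\ge0$ is a *hyperbolic time with rate $b$* for a sequence $(y_i)$ if
$$\sum_{i=k-j}^{k-1}\varphi^+(y_i)\ge bj\qquad(1\le j\le k).$$
For a point, we use its orbit. When no rate is mentioned, it is $4a$.

The next lemma is standard; it is proved in Section 6.1.

**Lemma 1.** *There are $\lambda>0$, $\Lambda>2$, $C_0>1$, radii $\rho_1$ and $\rho=\rho_1/(20C_0)$, and a neighbourhood $\mathcal U$ of $f$ in $\mathrm{Diff}^1(M)$ with the following properties. The maps in $\mathcal U$ are $\Lambda$-bi-Lipschitz, and their dominated splittings satisfy (2.2) without the terms $ak$. Also $|\varphi^\pm|\le\log\Lambda$ and $\mathrm{Lip}(\varphi^\pm)\sum_{j\ge0}\rho_1e^{-aj}\le a/2$. Moreover:*

(1) *Let $g_1,\dots,g_k\in\mathcal U$ and $s\Lambda^k\le\rho$. Let $D$ be an $F$-disc or a ball of radius $s$. The proportion of $D$ sent by $g_k\circ\dots\circ g_1$ into a given ball of radius $s'\ge s$ is at most $C(s'/s)^ue^{-\lambda k}$.*

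*Now let $g\in\mathcal U$, let $k$ be a hyperbolic time with rate $a$ for $x$, and put $\beta_j=\exp(-S_j\varphi^+(g^{k-j}x))\le e^{-aj}$.*

(2) *If $D$ is an $F$-disc with centre $x$ and radius $s$, and $s'\le\min(\rho,se^{ak}/C_0)$, then $g^kD$ contains an $F$-disc $D'$ with centre $g^kx$ and radius $s'$ such that*
$$d(g^{-j}y,g^{k-j}x)\le C_0s'\beta_j\qquad(y\in D',\ 0\le j\le k).$$

(3) *The distortion of $g^{-k}|D'$, that is, the largest ratio of its Jacobians at two points, is at most $\exp\big(C+C\sum_{j\le k}\omega_g(Ce^{-aj})\big)$. Here $\omega_g$ is the modulus of continuity of $Dg$.*

(4) *If $y,z$ lie on an $E$-disc, and both $g^{-j}y$ and $g^{-j}z$ are within $\rho_1\beta_j$ of $g^{k-j}x$ for all $j\le k$, then $d(y,z)\le Ce^{-10ak}$.*

Fix $\rho_2>0$ such that an $E$-disc and an $F$-disc of radius $\rho$ meet whenever their centres are $3\rho_2$-close. Fix a finite partition $\mathcal P$ of $M$ into sets of positive measure and diameter less than $\rho_2$.

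### 2.2. The perturbation result

Let $n$ be a large integer and $g\in\mathcal U$. An $F$-disc $W$ with centre $x$ and radius $\rho$ is *unstable* if $n^2$ is a hyperbolic time for $g^{-n^2}x$ and
$$d(g^{-j}y,g^{-j}x)\le\tfrac{\rho_1}{20}\exp\big(-S_j\varphi^+(g^{-j}x)\big)\qquad(y\in W,\ j\le n^2).$$
The discs of radius $\rho$ given by Lemma 1(2) at hyperbolic times $k\ge n^2$ are unstable.

Let $\mathcal B(\theta)$ be the set of points $x$ such that $|S_k\varphi^\pm(x)-k\int\varphi^\pm d\mu|>\theta n$ for some $k\le n$ and some sign. Put $\eta=a/20$.

**Proposition 1.** *Let $g_*\in\mathcal U$ be conservative and $C^\infty$. For arbitrarily large $n$ there are a conservative $C^\infty$ map $\hat g$, tending to $g_*$ in the $C^1$ topology as $n\to\infty$, a neighbourhood $\mathcal V\subset\mathcal U$ of $\hat g$ in $\mathrm{Diff}^1(M)$, and a family $\mathcal P^+\subset\mathcal P$ of total measure greater than $1/2$, such that for every $g\in\mathcal V$:*

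(1) *the distortion in Lemma 1(3) is at most $Ce^{k/n^3}$, where $C$ depends on $g_*$ but not on $n$;*

(2) *every unstable disc $W$ satisfies $\mu_W(\frac12W\cap\mathcal B(2\eta))\le n^{-3}$;*

(3) *for every unstable disc $W$, every $B\in\mathcal P^+$ and $k\in\{n,n+1\}$, there is $z\in W$ for which $k$ is a hyperbolic time with rate $5a$ and $d(g^kz,B)<\rho_2$.*

The proof occupies Sections 3–5. We first deduce Theorem 2.

### 2.3. Large deviations

**Lemma 2.** *If $n$ is large, there is $\gamma>0$ such that, for all $g\in\mathcal V$ and all large $\tau$,*
$$\mu\{x:\ S_\tau\varphi^-(x)\le5a\tau\}\le e^{-\gamma\tau}.$$

*Proof.* (**A.** Such an orbit is often atypical after a hyperbolic time.) Let $S_\tau\varphi^-(x)\le5a\tau$ and put $\Sigma_k=S_k\varphi^+(x)-4ak$. The hyperbolic times are the $k$ with $\Sigma_k=\max_{i\le k}\Sigma_i$.

Set $t_0=0$. While $t_i+n\le\tau$, let $t_{i+1}$ be the first hyperbolic time in $[t_i+n,\tau]$, or $\tau$ if there is none. Since $[t_i+n,t_{i+1})$ contains no hyperbolic time,
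$$\Sigma_{t_{i+1}}-\Sigma_{t_i+n}\le C+\max_{[t_i,t_i+n]}\Sigma-\Sigma_{t_i+n}.$$
The right side is always at most $Cn$. If $g^{t_i}x\notin\mathcal B(3\eta)$, it is at most $C+6\eta n$.

In the latter case, the sum of $\varphi^-$ over $[t_i,t_i+n)$ is at least $(7a-3\eta)n$. On $[t_i+n,t_{i+1})$ we use $\varphi^-\ge10a-\varphi^+$. The sum of $\varphi^-$ over $[t_i,t_{i+1})$ is then at least
$$6a(t_{i+1}-t_i)+(a-9\eta)n-C\ \ge\ 6a(t_{i+1}-t_i).$$
If $g^{t_i}x\in\mathcal B(3\eta)$, that sum is at least $6a(t_{i+1}-t_i)-Cn$. So this second case occurs at least $c\tau/n$ times.

Keep every $n$-th occurrence, after discarding the first $n$. We obtain $j=\lfloor c\tau/n^2\rfloor$ hyperbolic times $k_1<\dots<k_j\le\tau$ with $g^{k_i}x\in\mathcal B(3\eta)$, where $k_1$ and all the gaps are at least $n^2$.

(**B.** Prescribed times are unlikely.) Fix such times and an $F$-disc $D$ of radius $\rho$. Let $A=A(D;k_1,\dots,k_j)$ be the set of $x\in\frac14D$ for which all the $k_i$ are hyperbolic times and $g^{k_i}x\in\mathcal B(3\eta)$ for $i<j$. Put $A'=A\cap\mathcal B(3\eta)$.

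Choose a maximal set of points $x_\alpha\in A$ whose $k_1$-th iterates are $\rho/10$-separated in the intrinsic metric of $g^{k_1}D$. Let $W_\alpha\subset g^{k_1}D$ be the unstable discs centred at these iterates. The discs $\frac14W_\alpha$ cover $g^{k_1}A$, and the discs $\frac1{100}W_\alpha$ are disjoint. By Proposition 1(1),
$$\mu_D(A)\le Ce^{k_1/n^3}\sum_\alpha\mu_D\big(g^{-k_1}\tfrac1{100}W_\alpha\big)\cdot\max_\alpha\mu_{W_\alpha}\big(A'(W_\alpha;k_2-k_1,\dots,k_j-k_1)\big).$$
For $j=1$ the maximum is replaced by $C$. The sum is at most $C$.

The same inequality holds for $A'$, with the $x_\alpha$ chosen in $A'$. In that case the points of $g^{-k_1}W_\alpha$ stay within $Ce^{-a(n^2-n)}$ of the orbit of $x_\alpha$ during the first $n$ iterates. So they lie in $\frac12D\cap\mathcal B(2\eta)$. If $D$ is unstable, the sum is therefore at most $n^{-3}$, by Proposition 1(2). Induction on $j$ gives
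$$\mu_D(A)\le C^jn^{-3(j-1)}e^{\tau/n^3}.$$

(**C.** Summation.) There are at most $\binom\tau j\le(Cn^2)^j$ choices of times. So the set in the statement meets $\frac14D$ in measure at most $n^3(C/n)^je^{\tau/n^3}$. For $n$ large this decays exponentially in $\tau$. Cover $M$ by finitely many boxes smoothly foliated by $F$-discs, and apply Fubini's theorem. ∎

### 2.4. Proof of Theorem 2

By Fact 2, choose $g_*$ arbitrarily close to $f$. Proposition 1 and Lemma 2 give $\hat g_1$, $\mathcal V_1$, $\gamma_1$ and $\mathcal P^+$. Apply them again, in the symmetric setting, to $\hat g_1^{-1}$. We get a conservative smooth map $\hat g_2\in\mathcal V_1$, a family $\mathcal P^-$, a constant $\gamma_2$, and a neighbourhood $\mathcal V\subset\mathcal V_1$ of $\hat g_2$ on which the symmetric statements hold for $g^{-1}$. In particular,
$$\mu\Big\{y:\ \sum_{i<\tau}\varphi^+(g^{-i}y)\le5a\tau\Big\}\le e^{-\gamma_2\tau}.$$

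Shrink $\mathcal V$ so that $|\log\det Dg|<\frac12\min(\gamma_1,\gamma_2)$ on it. The change of variable $y=g^{\tau-1}x$ gives
$$\mu\{x:\ S_\tau\varphi^+(x)\le5a\tau\}\le e^{-\gamma_2\tau/2}.\tag{2.3}$$
This is where we use that $g$ is *nearly* conservative. Lemma 2, (2.3) and their symmetric versions prove assertion (2).

To prove (1), let $U,V$ be nonempty open sets. By (2.3) and the Borel–Cantelli lemma, almost every $x$ satisfies $S_\tau\varphi^+(x)-4a\tau\to\infty$, so it has infinitely many hyperbolic times. Take an $F$-disc $D\subset U$ centred at such a point, and a very large hyperbolic time $k_0$ of its centre. Choose $B\in\mathcal P^+\cap\mathcal P^-$, which is possible since both families have measure greater than $1/2$.

Suppose $k\ge k_0$ is a hyperbolic time for some $x_k\in\frac12D$. Then $g^kD$ contains an unstable disc $W$ centred at $g^kx_k$. For $k'\in\{k+n,k+n+1\}$, take $z\in W$ from Proposition 1(3) and put $x_{k'}=g^{-k}z$. Then $d(x_{k'},x_k)\le Ce^{-ak}$. Over any part of $[0,k)$, the sums of $\varphi^+$ along the two orbits differ by at most $a/2$. Hence $k'$ is a hyperbolic time for $x_{k'}$, and $g^{k'}x_{k'}$ is $\rho_2$-close to $B$.

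The displacements are summable and $k_0$ is large, so this step can be repeated indefinitely inside $\frac12D$. Every large integer is a sum of terms $n$ and $n+1$. Thus, for every large $k$, the set $g^kU$ contains an $F$-disc of radius $\rho$ centred $\rho_2$-close to $B$.

Symmetrically, some $g^{-k''}V$ contains an $E$-disc of radius $\rho$ centred $\rho_2$-close to $B$. The discs meet, so $g^{k+k''}U\cap V\ne\emptyset$ for all large $k$. ∎

## 3. A random perturbation at all scales

Let $\ell$ be a large tenth power. The parameters are
$$r=2^{-\ell},\qquad\varepsilon=\ell^{-2},\qquad L=2^{\ell^{0.5}},\qquad N=\ell^{0.6},\qquad R_0=2^{-\ell^{0.7}},$$
$$n_0=2^{5\ell^{0.7}},\qquad n=n_0^2,\qquad N_1=\ell^{0.8},\qquad N_2=\ell^{0.9}.$$

### 3.1. The construction

Fix a small dyadic number $R_*$. For each dyadic $R\in[r,R_*]$, choose a maximal $R$-separated set $\{p_i\}$. Put $Q_i=B(p_i,bR)$, where $b$ is a large constant.

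Fix compactly supported divergence-free fields $X_1,\dots,X_d$ on $\mathbb R^d$ that equal the coordinate fields on a large ball. For $t$ in the unit ball of $\mathbb R^d$, let the *kick* $h_{i,t}$ be the time-one map of $C\varepsilon R\sum_jt_jX_j((\cdot-p_i)/R)$ in a conservative chart. The constants can be fixed so that:

- $h_{i,t}$ is conservative and supported in $Q_i$. It moves points by at most $C\varepsilon R$, and $\|Dh_{i,t}-\mathrm{Id}\|\le C\varepsilon$, $\|D^2h_{i,t}\|\le C\varepsilon/R$.
- If $x\in B(p_i,4R)$ and $t$ is uniformly distributed, then $h_{i,t}(x)$ has a density. This density is at most $C(\varepsilon R)^{-d}$, and at least $c(\varepsilon R)^{-d}$ on $B(x,\varepsilon R)$.

Divide the indices of each scale into a bounded number of *layers*, in each of which the $Q_i$ are disjoint. Take independent uniform variables $t_i$, and let $H_R$ be the composition, layer by layer, of the kicks $h_{i,t_i}$ of scale $R$. Set
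$$g_0=g_*\circ H_{R_*}\circ\dots\circ H_{2r}\circ H_r,\qquad\hat g=g_0\circ H,$$
where $H$ is an independent copy of $H_r$.

There are at most $C\ell$ layers. So, for all values of the variables, these maps are $C/\ell$-close to $g_*$ in the $C^1$ topology, and
$$\omega_{\hat g}(s)\le C\min(s+1/\ell,\ s/r).\tag{3.1}$$

We say that $x$ *reads* the variable $t_i$ of scale $R$ if $d(x,p_i)\le(b+1)R$. Two points reading the same variable are within $b'R$ of each other, where $b'=2b+2$. Finer kicks are applied first, so the image of $x$ depends only on the variables it reads. If $x\in B(p_i,R)$, then, given all variables other than $t_i$, the image of $x$ has density at most $C(\varepsilon R)^{-d}$.

### 3.2. Almost periodic points

Let $Z(T,s)$ be the set of $x$ such that $d(g_0^kx,x)\le s$ for some $1\le k\le T$.

**Lemma 3.** *With probability at least $1/2$, for all $1\le T\le\ell$ and $s\ge r$, the set $Z(T,s)$ is covered by $\ell^{CT}$ balls of radius $s$.*

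*Proof.* Fix $x$. Put $x_k=g_0^kx$ and $\sigma_k=\min_{0\le i<j\le k}d(x_i,x_j)$, with $\sigma_0=\infty$. We prove by induction that
$$\mathbb P(\sigma_k\le s)\le K^ks^d\qquad(k\le\ell,\ s\ge r),\qquad\text{where }K=C\ell^{2d+2}.$$

The event $\sigma_{k-1}\le\max(s,b'r)$ has probability at most $CK^{k-1}s^d$. For dyadic $R\in[r,R_*)$, let $E_R$ be the event $b'R<\sigma_{k-1}\le2b'R$. Let $E_{R_*}$ be the event $\sigma_{k-1}>b'R_*$. In all cases $\mathbb P(E_R)\le CK^{k-1}R^d$.

Split $E_R$ according to the first index $i$ of scale $R$ with $x_{k-1}\in B(p_i,R)$. On the part with index $i$, none of $x_0,\dots,x_{k-2}$ reads $t_i$. So this part, and the points $x_0,\dots,x_{k-1}$ on it, are determined by the other variables. Hence, given $E_R$, the point $x_k$ falls within $s$ of an earlier point with probability at most $Ck(s/\varepsilon R)^d$. Summing over $R$ completes the induction.

By Fubini's theorem and Markov's inequality, with probability at least $1/2$ we have $\mu(Z(T,s))\le\ell^3K^Ts^d$ for all $T\le\ell$ and all dyadic $s\ge r$. The $s$-neighbourhood of $Z(T,s)$ lies in $Z(T,3\Lambda^Ts)$. This bounds the size of any $s$-separated subset of $Z(T,s)$, as required. ∎

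## 4. Fast mixing in the presence of noise

Write $\|\cdot\|$ for the $L^2(\mu)$ norm, and $L^2_0$ for the real functions of mean zero. The *energy at scale $s$* is
$$\mathcal E_s(\psi;A)=s^{-d}\int_A\int_{B(x,s)}|\psi(x)-\psi(y)|^2\,d\mu(y)\,d\mu(x),\qquad\mathcal E_s(\psi)=\mathcal E_s(\psi;M).$$
Fix partitions of $M$ into *cells* of diameter less than $s$ and volume at least $cs^d$. Let $\Pi_s$ be the conditional expectation on the cells. The following facts are proved in Section 6.2.

**Lemma 4.** *Let $\psi\in L^2_0$, and let $\phi$ be a conservative $\Lambda$-bi-Lipschitz map.*

(1) *$cs^2\|\psi\|^2\le\mathcal E_s(\psi)\le C\|\psi\|^2$, and $\mathcal E_{s'}(\psi)\le C(s'/s)^2\mathcal E_s(\psi)$ for $s'\ge s$.*

(2) *$\mathcal E_s(\psi\circ\phi)+\mathcal E_s(\Pi_s\psi)+\|\psi-\Pi_s\psi\|^2\le C\mathcal E_s(\psi)$.*

(3) *If $\phi$ moves points by at most $s/2$, then $\|\psi\circ\phi-\psi\|^2\le C\mathcal E_s(\psi)$.*

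(4) *If $\phi$ is $2$-Lipschitz and moves points by at most $R$, then $\mathcal E_{s/2}(\psi\circ\phi;B(p,R))\le C\mathcal E_s(\psi;B(p,2R))$.*

(5) *If $\psi=\Pi_s\psi$, then $\|\psi\|^2_{L^{2d/(d-2)}}\le Cs^{-2}\mathcal E_s(\psi)$.*

### 4.1. Gaining one scale

**Lemma 5.** *The map $g_0$ can be chosen so that the conclusion of Lemma 3 holds and, for all dyadic $R\in[Lr,R_0]$ and all $\psi\in L^2_0$,*
$$\mathcal E_R(\psi)\le\ell^5\max_{|k|\le N}\mathcal E_{R/L}(\psi\circ g_0^k).$$

*Proof's preview.* A function whose $N$-th iterates in both directions are regular at scale $R/L$ cannot concentrate its energy on a single $Q_i$. The matrix Chernoff bound then allows us to replace each kick by its average, for all such functions at once. The averaged kicks control the energy at scale $\varepsilon R$.

*Proof.* Fix a layer $h$ of scale $R$, with index set $\mathcal I$, and condition on all other layers. Write $g_0=\phi_1\circ h\circ\phi_2$, where $\phi_2$ consists of the kicks applied before $h$. Then
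$$G=\phi_2\circ g_0\circ\phi_2^{-1}=(\phi_2\circ\phi_1)\circ h$$
is conservative and belongs to $\mathcal U$.

Put $s=R/L$ and $\Pi=\Pi_s$. Let $V$ be the space of pairs $w=(w_1,w_2)$ of functions in $\Pi L^2_0$; its dimension is at most $Cr^{-d}$. Define
$$\mathcal R(w)=\mathcal E_s(w_1)+\mathcal E_s(w_2),\qquad v^-=w_1\circ G^{-N},\qquad v^+=w_2\circ G^N\circ h^{-1}.$$

(**A.** No single kick matters much.) We claim that, for all values of the variables,
$$\int_{Q_i}\big(|v^-|^2+|v^+|^2\big)\le\epsilon\,\mathcal R(w),\qquad\epsilon=e^{-\lambda N/4}.\tag{4.1}$$
Indeed, $\int_{Q_i}|v^-|^2=\int\theta w_1^2$, where $\theta=\Pi1_{G^{-N}Q_i}$. We have $\int\theta\le CR^d$. By Lemma 1(1), $\theta\le CL^de^{-\lambda N}$. Hölder's inequality and Lemma 4(5) give
$$\int\theta w_1^2\le\|\theta\|_{L^{d/2}}\,Cs^{-2}\mathcal E_s(w_1)\le C\big(L^de^{-\lambda N}\big)^{1-2/d}L^2\,\mathcal E_s(w_1).$$
Since $d\ge3$ and $\log L=o(N)$, this is at most $\epsilon\mathcal E_s(w_1)$. The term $v^+$ is treated in the same way, using $hQ_i=Q_i$ and the invariance of $\mu$.

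(**B.** Averaging the kicks.) For $I\subset\mathcal I$ and $i\in I$, put $Q_I=\bigcup_{j\in I}Q_j$ and
$$A^-_{i,I}=\{x\in Q_i:\ G^{-k}x\notin Q_I\ \text{for}\ 1\le k\le N\},$$
$$A^+_{i,I}=\{y\in Q_i:\ G^kh^{-1}y\notin Q_I\ \text{for}\ 1\le k\le N\}.$$
These sets, and the values of $v^\pm$ on $A^\pm_{i,I}$, do not depend on the variables $t_j$ with $j\in I$. Hence neither do the quadratic forms on $V$
$$Y_{i,I}(t)=\int_{A^-_{i,I}\cap h_{i,t}^{-1}A^+_{i,I}}|v^--v^+\circ h_{i,t}|^2.$$
By (4.1), $0\le Y_{i,I}(t)\le2\epsilon\mathcal R$. Let $\overline Y_{i,I}$ be the average of $Y_{i,I}(t)$ over $t$.

Condition on the variables outside $I$. Apply Fact 3 to the independent forms $Y_{i,I}(t_i)$, together with $\lceil1/\epsilon\rceil$ equal deterministic summands adding up to $\mathcal R$, after normalizing by the total mean. Except with probability $Cr^{-d}e^{-1/(16\epsilon)}\le r^{4d}$, we get, on all of $V$,
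$$\sum_{i\in I}\overline Y_{i,I}\le2\sum_{i\in I}Y_{i,I}(t_i)+\mathcal R\le2\|v^--v^+\circ h\|^2+\mathcal R.\tag{4.2}$$

Now choose $I$ at random, including each index independently with probability $1/(4N)$. By Markov's inequality, outside an event of probability $r^{2d}$ for the kicks, (4.2) fails only for a set of $I$ of probability at most $r^{2d}$. For those $I$, the left side is still at most $Cr^{-d}\mathcal R$.

Write $A_i^\pm$ and $\overline Y_i$ for the objects with $I=\{i\}$. The orbit segments attached to $x\in A_i^-$ and $y\in A_i^+$ meet at most $2N$ other supports. So the event that $i\in I$, $x\in A^-_{i,I}$ and $y\in A^+_{i,I}$ has probability at least $1/(8N)$. Averaging over $I$ gives
$$\sum_{i\in\mathcal I}\overline Y_i\le CN\big(\|v^--v^+\circ h\|^2+\mathcal R\big)\quad\text{on }V.\tag{4.3}$$

There are at most $C\ell$ layers. We can therefore fix $g_0$ so that (4.3) holds for every layer considered and the conclusion of Lemma 3 holds.

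(**C.** Choice of $w$.) Given $\psi$, let $\mathcal F$ be the maximum in the statement. Put $\xi=\psi\circ\phi_2^{-1}$ and take
$$w_1=\Pi(\xi\circ G^N),\qquad w_2=\Pi(\xi\circ G^{-N}).$$
Since $\xi\circ G^k=\psi\circ g_0^k\circ\phi_2^{-1}$, Lemma 4(2) shows that $\mathcal R(w)$, $\|v^--\xi\|^2$ and $\|v^+-\xi\circ h^{-1}\|^2$ are at most $C\mathcal F$. So (4.3) gives $\sum\overline Y_i\le CN\mathcal F$. With $\xi^-=\Pi\xi$ and $\xi^+=\Pi(\xi\circ h^{-1})$, we also have $\|v^\pm-\xi^\pm\|^2\le C\mathcal F$.

(**D.** Supports without short returns.) Let $T=\lceil C_1\ell^{0.5}\rceil$, with $C_1$ large. Call $i$ *good* if $G^kQ_i\cap Q_i=\emptyset$ for $1\le k\le T$. For such $i$, Lemma 1(1) gives
$$\mu(Q_i\setminus A_i^\pm)\le Ce^{-\lambda T}R^d.$$
Hence each of $A_i^\pm$ fills at least half of every cell contained in $Q_i$.

By the lower bound on the density of a kick,
$$\overline Y_i\ge c(\varepsilon R)^{-d}\iint|v^-(x)-v^+(y)|^2,$$
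the integral being over $x\in A_i^-\cap B(p_i,4R)$ and $y\in A_i^+\cap B(x,\varepsilon R)$.

Replace $v^\pm$ by $\xi^\pm$; after summing over $i$, this costs at most $C\mathcal F$. The functions $\xi^\pm$ are constant on cells, and $s\ll\varepsilon R$. So the restrictions to $A_i^\pm$ can be dropped, at the price of a factor $4$ and of smaller radii. Finally replace $\xi^-$ by $\xi$. We get
$$\sum_{i\ \rm good}(\varepsilon R)^{-d}\int_{B(p_i,3R)}\int_{B(x,\varepsilon R/2)}|\xi(x)-\xi^+(y)|^2\le CN\mathcal F.$$
Comparing two nearby points $x,x'$ through a common $y$ gives
$$\sum_{i\ \rm good}\mathcal E_{\varepsilon R/4}(\xi;B(p_i,2R))\le CN\mathcal F.$$

(**E.** The remaining supports.) If $i$ is not good, then $p_i$ is within $CR$ of $Z(T,CR)$. By Lemma 3 there are at most $\ell^{CT}\le1/\epsilon$ such indices. For each of them, by (4.1),
$$\mathcal E_{\varepsilon R/4}(\xi;B(p_i,2R))\le C\int_{Q_i}\xi^2\le C\int_{Q_i}|\xi-v^-|^2+C\epsilon\mathcal F.$$
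Their total contribution is at most $C\mathcal F$.

Apply Lemma 4(4) to $\psi=\xi\circ\phi_2$ and sum over the layers of scale $R$. The balls $B(p_i,R)$ cover $M$, so $\mathcal E_{\varepsilon R/8}(\psi)\le CN\mathcal F$. By Lemma 4(1), $\mathcal E_R(\psi)\le C\varepsilon^{-2}N\mathcal F\le\ell^5\mathcal F$. ∎

From now on $g_0$ is fixed. We have $r=R_0L^{-J}$ with $J=\ell^{0.5}-\ell^{0.2}$. Lemma 4(1) at scale $R_0$, followed by $J$ applications of Lemma 5, gives
$$\|\psi\|^2\le2^{3\ell^{0.7}}\max_{|k|\le JN}\mathcal E_r(\psi\circ g_0^k)\qquad(\psi\in L^2_0).\tag{4.4}$$

### 4.2. The noisy chain

Consider the Markov chain that applies $g_0\circ H$ with a fresh copy of $H$ at each step. It preserves $\mu$. Its transition densities are at most $\ell^Cr^{-d}$ and are supported in balls of radius $Cr$. Its operator is $P\psi=\mathbb E(\psi\circ g_0\circ H)$.

**Lemma 6.** *From any starting point, the law of the chain after $n_0$ steps is within $r$ of $\mu$ in total variation.*

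*Proof.* The difference $\|\psi\|^2-\|P\psi\|^2$ is the integral over $M$ of the variance of $\psi\circ g_0\circ H$. Write $H=\phi_1\circ h\circ\phi_2$, where $h$ is one layer, and put $\xi=\psi\circ g_0\circ\phi_1$. The variance is at least the expected conditional variance given the other layers. By the lower bound on the density of a kick, the integral of this conditional variance is at least $c\sum_i\mathcal E_{\varepsilon r/2}(\xi;B(p_i,2r))$, the sum being over the layer. Summing over the layers and using Lemma 4, we obtain
$$\mathcal E_r(\psi)\le\ell^C\big(\|\psi\|^2-\|P\psi\|^2\big),\qquad\|P\psi-\psi\circ g_0\|^2\le C\mathcal E_r(\psi).$$

For $\psi\in L^2_0$, put $\psi_k=P^k\psi$ and $\Delta=\|\psi\|^2-\|\psi_{2JN+1}\|^2$. For $k\le2JN$, both $\mathcal E_r(\psi_k)$ and $\|\psi_{k+1}-\psi_k\circ g_0\|^2$ are at most $\ell^C\Delta$. Telescoping gives
$$\|\psi_{JN}\circ g_0^k-\psi_{JN+k}\|^2\le\ell^C\Delta\qquad(|k|\le JN),$$
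and so $\mathcal E_r(\psi_{JN}\circ g_0^k)\le\ell^C\Delta$. By (4.4),
$$\|\psi_{2JN+1}\|^2\le\|\psi_{JN}\|^2\le2^{4\ell^{0.7}}\Delta.$$
Thus $\|P^{2JN+1}\|^2\le1-2^{-4\ell^{0.7}-1}$ on $L^2_0$. It follows that $P^{n_0-1}$ and its adjoint have norm at most $r^{2d}$ on $L^2_0$. After one step, the law of the chain has density at most $\ell^Cr^{-d}$. The lemma follows. ∎

## 5. Freezing the noise: proof of Proposition 1

It remains to choose $H$. Put
$$Z=Z(2N_1,r\Lambda^{3N_1}),\qquad Z'=\{x:\ d(g_0^jx,Z)\le r\Lambda^{2N_2}\ \text{for some}\ 0\le j<N_2\}.$$
By Lemma 3, $Z$ is covered by $\ell^{CN_1}$ balls of radius $r$. Hence $Z'$ is covered by $r^{-o(1)}$ balls of radius $r^{1-o(1)}$.

Fix a $\Lambda^{-3n^2}$-dense set $\mathcal N\subset M$ with at most $C\Lambda^{3dn^2}$ points. Call $y\in\mathcal N$ *admissible* if $n^2$ is a hyperbolic time with rate $2a$ for $y$ under $\hat g$, and $\hat g^{n^2}y\notin Z'$. In that case let $D_y$ be the $F$-disc of radius $r$ centred at $\hat g^{n^2}y$ that Lemma 1(2) produces from the flat disc of radius $\rho$ at $y$.

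For a Borel set $\mathcal S$ of paths $(y_0,\dots,y_{n+1})$, let $p(\mathcal S)$ be the supremum, over all $(y_0,\dots,y_{N_1})$, of the probability that the noisy chain started at $y_{N_1}$ completes this segment to a path in $\mathcal S$. Put $\delta=e^{-\lambda N_1/2}$.

### 5.1. Discs follow the chain

**Lemma 7.** *Fix $\eta_0>0$ and a bounded number of sets $\mathcal S$. For $\ell$ large, $H$ can be chosen so that, for every admissible $y$ and each $\mathcal S$, the proportion of points of $D_y$ whose $\hat g$-orbit belongs to $\mathcal S$ is at most $(1+\eta_0)(p(\mathcal S)+\delta)$.*

*Proof.* Fix $y$. Reveal successively the variables of $H$ read by the points within $C_0r$ of $y,\hat gy,\dots,\hat g^{n^2-1}y$. These $O(n^2)$ variables determine whether $y$ is admissible. By Lemma 1(2), they also determine $D_y$.

Suppose $y$ is admissible, and make $n^3$ successive *trials*. In each, choose a point uniformly in $D_y$ and follow its orbit for $n+1$ steps, revealing the variables it reads. At most $Cn^4$ variables are revealed in all. We claim that, given everything revealed before it, each trial belongs to $\mathcal S$ with probability at most $p(\mathcal S)+\delta$.

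Let $(y_t)$ be the process that starts uniformly in $D_y$, follows $\hat g$ for $N_1$ steps, and then follows the noisy chain. A *collision* occurs at a time $t\ge N_1$ if $y_t$ reads a variable that was revealed before the trial or was read by some $y_j$ with $j<t$. Unrevealed variables are independent and uniform. So the true orbit and $(y_t)$, stopped at the first collision, have the same law. It suffices to bound the probability of a collision by $\delta$.

For a ball $B$ of radius $Cr$ we have
$$\mathbb P(y_t\in B)\le\ell^Ce^{-\lambda\min(t,N_2)},\tag{5.1}$$
$$\mathbb P(y_t\in B\mid y_0,\dots,y_{t-N_1})\le\ell^Ce^{-\lambda N_1}\qquad(t\ge2N_1).\tag{5.2}$$
For $t\le N_2$, (5.1) is Lemma 1(1), because $y_0$ is independent of the maps applied. It implies that $y_{N_2+1}$ has density at most $\ell^Cr^{-d}e^{-\lambda N_2}$. This bound persists afterwards, since the chain preserves $\mu$. For (5.2), one step of the chain gives a density at most $\ell^Cr^{-d}$ on a ball of radius $Cr$, and Lemma 1(1) applies to the next $N_1-1$ steps.

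There are three kinds of collision.

(i) *With a variable revealed before the trial.* By (5.1), the probability is at most $n^5\ell^Ce^{-\lambda N_1}$.

(ii) *With $y_j$, where $t-j>2N_1$.* By (5.2), the probability is at most $n^2\ell^Ce^{-\lambda N_1}$.

(iii) *With $y_j$, where $t-j\le2N_1$.* Each step differs from $g_0$ by at most $r$, so $y_j\in Z$. This is impossible for $j<N_2$, because the centre of $D_y$ is not in $Z'$. For $j\ge N_2$, (5.1) bounds the total probability by $n\,\ell^{CN_1}e^{-\lambda N_2}$.

Since $\log n=o(N_1)$ and $N_1\log\ell=o(N_2)$, the sum is less than $\delta$. This proves the claim.

Let $\Phi$ be the proportion in the statement, set to $0$ if $y$ is not admissible. The probability that all the trials belong to $\mathcal S$ is $\mathbb E\Phi^{n^3}$, and by the claim it is at most $(p(\mathcal S)+\delta)^{n^3}$. By Markov's inequality, the asserted bound fails with probability at most $(1+\eta_0)^{-n^3}$. Since $\#\mathcal N\le C\Lambda^{3dn^2}$, a union bound finishes the proof. ∎

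### 5.2. The sets of paths

Let $\mathcal S_0$ be the set of paths for which, for some $k\le n$ and some sign, the sum of $\varphi^\pm$ over the first $k$ points differs from $k\int\varphi^\pm d\mu$ by more than $\eta n$. The first $2n_0$ terms contribute $O(n_0)=o(n)$. Split the other times into residue classes modulo $n_0$. By Lemma 6, the positions in each class are within $n_0r$, in total variation, of independent samples of $\mu$. Hoeffding's inequality gives $p(\mathcal S_0)\le r^{1/2}$.

Next consider the stationary chain $(y_t)_{t\in\mathbb Z}$. Let $\mathcal H$ be the event that $\sum_{i=1}^j\varphi^+(y_{-i})\ge7aj$ for all $j\ge1$. By (2.1) and the maximal ergodic theorem, $\mathbb P(\mathcal H)\ge99/100$. Let $\mathcal P^+$ consist of the $B\in\mathcal P$ with
$$\mathbb P(\mathcal H\cap\{y_0\in B\})\ge\mu(B)/2.$$
The other elements of $\mathcal P$ have total measure at most $1/50$.

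For $B\in\mathcal P^+$ and $k\in\{n,n+1\}$, let $\mathcal S_{k,B}$ be the complement of the set of paths for which $y_k\in B$ and $k$ is a hyperbolic time with rate $6a$. By Lemma 6, a path is stationary from time $2n_0$ on, up to an error $r$ in total variation. Its first $2n_0$ terms change the sums by $o(n)$. Hence $p(\mathcal S_{k,B})\le1-\mu(B)/2+r$.

Apply Lemma 7 to these sets, with $\eta_0=\frac14\min_{B\in\mathcal P}\mu(B)$. This fixes $\hat g$. On every $D_y$:

- the proportion of orbits in $\mathcal S_0$ is at most $C\delta$;
- for each $k$ and $B$, some orbit is not in $\mathcal S_{k,B}$.

### 5.3. Passing to nearby diffeomorphisms

By (3.1), $\sum_j\omega_{\hat g}(Ce^{-aj})\le C$. Indeed, the first $C\ell$ terms are at most $Ce^{-aj}+C/\ell$, and the remaining ones are dominated by a geometric series. Since $\omega_g\le\omega_{\hat g}+C\,d_{C^1}(g,\hat g)$, assertion (1) of Proposition 1 holds if $\mathcal V$ is small enough.

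Shrink $\mathcal V$ so that, for $g\in\mathcal V$, the orbits of any point under $g$ and $\hat g$ stay $\Lambda^{-4n^2}$-close for $n^2$ steps in both directions. Let $W$ be an unstable disc for $g$, with centre $x$, and put $\beta_j=\exp(-S_j\varphi^+(\hat g^{-j}x))$, the sum being taken along $\hat g$. Then $\beta_j\ge\Lambda^{-n^2}$ for $j\le n^2$. Also, $n^2$ is a hyperbolic time with rate $3a$ for $\hat g^{-n^2}x$ under $\hat g$, and
$$d(\hat g^{-j}z,\hat g^{-j}x)\le\rho_1\beta_j/10\qquad(z\in W,\ j\le n^2).$$

Let $x'\in\frac12W$ satisfy $d(x',Z')>r$. Choose $y\in\mathcal N$ within $\Lambda^{-3n^2}$ of $\hat g^{-n^2}x'$. The orbits of these two points stay $\Lambda^{-2n^2}$-close for $n^2$ steps. By the choice of $\rho_1$, the sums of $\varphi^+$ along the orbits of $y$ and $\hat g^{-n^2}x$ differ by at most $a$. So $y$ is admissible, and Lemma 1(2) gives
$$d(\hat g^{-j}z,\hat g^{-j}x)\le\rho_1\beta_j\qquad(z\in D_y,\ j\le n^2).$$

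Let $\pi:D_y\to W$ be the projection along $E_x$ in the chart $\exp_x$. It is uniformly bi-Lipschitz, and its image contains the $r/4$-neighbourhood of $x'$ in $W$. By Lemma 1(4), $d(z,\pi z)\le Ce^{-10an^2}$. Therefore the $g$-orbit of $\pi z$ stays $r$-close to the $\hat g$-orbit of $z$ for $n+1$ steps.

The $2r$-neighbourhood of $Z'$ meets $W$ in measure at most $r^{1/2}$. In particular such points $x'$ exist. Assertion (3) follows by taking $\pi z$, where the orbit of $z\in D_y$ is not in $\mathcal S_{k,B}$.

Finally, cover the part of $\frac12W$ outside that neighbourhood by at most $Cr^{-u}$ images $\pi(D_y)$. If $\pi z\in\mathcal B(2\eta)$, then the orbit of $z$ is in $\mathcal S_0$. Hence
$$\mu_W\big(\tfrac12W\cap\mathcal B(2\eta)\big)\le r^{1/2}+C\delta\le n^{-3}.$$
This is assertion (2). Proposition 1 is proved, and with it Theorems 1 and 2. ∎

## 6. Appendix

### 6.1. Proof of Lemma 1

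Since $f$ is conservative, $|\det(Df^k|E)|\,|\det(Df^k|F)|$ is bounded away from $0$ and $\infty$. By domination,
$$|\det(Df^k|F)|^{1/u}\ge\kappa^{-k}|\det(Df^k|E)|^{1/(d-u)}.$$
Hence $|\det(Df^k|F)|\ge ce^{2\lambda k}$ for some $\lambda>0$.

Consider two orbits, under a sequence of maps in $\mathcal U$, that remain $2\rho_1$-close. In exponential charts, the mean value theorem shows that their difference evolves under linear maps close to $Df$. Apply (2.2) and the volume estimate to blocks of a fixed large length. If the cones are thin and $\rho_1$ and $\mathcal U$ are small, we obtain the following along such orbits:

- secants and tangent planes of $F$-discs remain in a thin cone around $F$;
- these secants are expanded by at least $ce^{S_k\varphi^+}$, and $u$-dimensional volume by at least $ce^{\lambda k}$;
- secants of $E$-discs remain in a thin cone around $E$ under backward iteration, and are expanded by at least $ce^{S_k\varphi^-}$.

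The same estimates hold for tangent vectors, which gives (2.2) for $g\in\mathcal U$ without the terms $ak$.

(1) The image of the disc is a Lipschitz graph. Its part inside a ball of radius $s'$ thus has volume at most $Cs'^u$, and we divide by the volume expansion. The case of a ball follows by Fubini's theorem.

(2) Take the connected component of $x$ in the set of points of $D$ whose orbits remain $\rho_1$-close to that of $x$ up to time $k$. Its image is a Lipschitz graph. By the expansion of secants, a point of this graph lying over the $s'$-ball satisfies the stated inequalities, for a suitable $C_0$. They show that it is not the image of a boundary point of the component. So the graph covers the $s'$-ball.

(3) Follow two points of $g^{-k}D'$. At time $i$, let $d_i\le Ce^{-a(k-i)}$ be their distance and $\vartheta_i$ the distance between the tangent planes. The derivative contracts the cone of $u$-planes, so
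$$\vartheta_{i+1}\le\kappa'\vartheta_i+C\big(d_i+\omega_g(d_i)\big)$$
for some $\kappa'<1$. The logarithms of the one-step Jacobians differ by at most $C(\vartheta_i+d_i+\omega_g(d_i))$. Summing over $i$ gives the bound.

(4) We have $c\,e^{S_k\varphi^-(x)}d(y,z)\le d(g^{-k}y,g^{-k}z)\le2\rho_1e^{-S_k\varphi^+(x)}$. Now use (2.1). ∎

### 6.2. Proof of Lemma 4

Let $v$ be the average of $\psi$ against a smooth Markov kernel supported in $\{d(x,y)<s\}$, of size $O(s^{-d})$ and gradient $O(s^{-d-1})$. By the Cauchy–Schwarz inequality,
$$\|\psi-v\|^2+s^2\|\nabla v\|^2\le C\mathcal E_s(\psi).$$
Clearly $\mathcal E_{s'}(v)\le Cs'^2\|\nabla v\|^2$, and $\mathcal E_{s'}(\xi)\le C\|\xi\|^2$ for every $\xi\in L^2$. With the Poincaré inequality, this gives (1).

In (2), the bound on $\|\psi-\Pi_s\psi\|^2$ is the Cauchy–Schwarz inequality on each cell, and it implies the bound on $\mathcal E_s(\Pi_s\psi)$. The bound on $\mathcal E_s(\psi\circ\phi)$ follows from a change of variables and (1). For (3), compare $\psi(x)$ and $\psi(\phi x)$ with $\psi(y)$ and average over $y\in B(x,s/2)$. Assertion (4) is a change of variables.

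For (5), put $p=2d/(d-2)$. On each cell $\Delta$ we have $\sup_\Delta|\psi-v|^2\le Cs^{-d}\mathcal E_{2s}(\psi;\Delta)$. The $\ell^p$ norm of a sequence is at most its $\ell^2$ norm, so
$$\|\psi-v\|_{L^p}^2\le Cs^{2d/p-d}\mathcal E_{2s}(\psi)\le Cs^{-2}\mathcal E_s(\psi).$$
The Sobolev inequality for $v$ completes the proof. ∎
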